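# On the exchange magnetism of hydrogen crystals: A rigorous derivation of the Heisenberg model from the Coulomb Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We clamp protons on an arbitrary three-dimensional periodic set with nearest-neighbour distance $R$ and add one electron per proton. All interactions are unscreened Coulomb forces. For large $R$ and at low temperature, we prove that the free energy per electron is, up to a constant, that of a spin-$\frac12$ Heisenberg model with couplings of order $e^{-2|a-b|}$. The remainder is at most $e^{-(3-\eta)R}$, with $\eta>0$ arbitrarily small. It is uniform in the volume, down to zero temperature. For an explicit crystal, the model reduces further to the spin-1 Heisenberg ferromagnet on $\mathbb Z^3$.

**MSC-2020 number:** 81V70, 82B10, 82B21, 82D40.

## 1. Introduction & the main result.

### 1.1. A historical review.

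In 1928, Heisenberg [Hei] proposed that the Coulomb forces and the Pauli principle produce an interaction $\sum J_{ab}\,\mathbf S_a\cdot\mathbf S_b$ between atomic spins. His argument extrapolates the Heitler–London theory of H$_2$ to a crystal. Slater [Sl] objected that the neglected overlap integrals become dominant when the number of atoms is large. Herring [Her] answered with a heuristic theory in which the spin Hamiltonian becomes exact at large separation. For two hydrogen atoms, the formal calculation of Herring and Flicker [HF] gives $J\approx1.64\,R^{5/2}e^{-2R}$. Thouless [Th] recast the theory in terms of rare permutations of particles. In 1984, Simon [Si2] included the verification of Heisenberg's picture in a realistic system in his list of open problems.

The rigorous results concern neighbouring questions. The thermodynamic limit of Coulomb crystals exists [Fe, HLS]. For a fixed number of distant atoms, the van der Waals asymptotics of the energy is known [MS, AS], but it does not detect exchange. Effective spin Hamiltonians [DFF] and magnetic ground states [Li, Ta] have been obtained from Hubbard models, in which the lattice description is postulated. Recent preprints [O1, O2] establish low-temperature order for the Heisenberg ferromagnet itself.

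### 1.2. Why is the Coulomb crystal difficult?

To our knowledge, the Heisenberg model has not been derived from the Coulomb Hamiltonian uniformly in the volume. There are three obstacles. The spin band has extensive width, so no spectral gap isolates it. Exchange is exponentially smaller than the van der Waals energy, which must therefore be controlled to all orders. Finally, the dipolar interaction is not summable in three dimensions, and a small polarization could create voltages that ionize distant atoms.

Our starting point is Savoie's treatment of non-interacting electrons [Sa]. He uses a geometric perturbation theory to replace a dilute crystal by single atoms, with an exponentially small error in a bulk magnetic quantity. We make this replacement for interacting electrons, in configuration space and in imaginary time, and we identify the leading exponentially small term.

### 1.3. The setting and the main result.

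Let $\mathcal X\subset\mathbb R^3$ be invariant under a lattice $\mathcal L$ of rank three, with minimal distance $1$. The protons occupy the image $\Lambda$ of $R\mathcal X$ in the torus $\mathbb T=\mathbb R^3/RL\mathcal L$. Put $N=|\Lambda|$, and write $|x-y|$ for the distance on $\mathbb T$. The periodic Coulomb potential is
$$v(x)=\frac{4\pi}{|\mathbb T|}\sum_{p\ne0}\frac{e^{ip\cdot x}}{|p|^2}.$$
On $\bigwedge^NL^2(\mathbb T;\mathbb C^2)$, in atomic units, consider
$$H=\sum_{i=1}^N\Big(-\tfrac12\Delta_i-\sum_{a\in\Lambda}v(x_i-a)\Big)+\sum_{i<j}v(x_i-x_j)+\sum_{\{a,b\}}v(a-b)-BS^3,$$
where $S^3$ is the third component of the total spin. Set
$$f(\beta,B)=-\frac1{\beta N}\log\operatorname{Tr}e^{-\beta H},\qquad \mathsf m(\beta,B)=-\partial_B^+f(\beta,B).$$

A *bond* is a pair $\{a,b\}\subset\Lambda$ with $0<|a-b|<3R/2$. Let $f^{\rm H}(\beta,B)$ be the free energy per site of the spin-$\frac12$ Hamiltonian
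$$H^{\rm H}=\sum_{\text{bonds}}J_{ab}\,\mathbf S_a\cdot\mathbf S_b-BS^3 .$$

Let $f_L^{\rm F}(\theta,s)$ be the free energy per site, at temperature $\theta$, of the spin-1 ferromagnet $-\sum_{\langle x,y\rangle}\mathbf T_x\cdot\mathbf T_y-s\sum_xT^3_x$ on $(\mathbb Z/L\mathbb Z)^3$. Its spontaneous magnetization is $\mathsf m_*(\theta)=-\partial_s^+\lim_Lf^{\rm F}_L(\theta,s)|_{s=0}$.

**Theorem 1.1.** *Let $0<\eta\le1/100$. There are $R_0,L_0$, depending only on $\mathcal X,\mathcal L,\eta$, with the following property. For $R\ge R_0$ and $L\ge L_0$, there exist a number $E$ and couplings $J_{ab}$, independent of $\beta$ and $B$, such that:*

(i) *For all $e^{3R/2}\le\beta\le\infty$ and $|B|\le e^{-R}$,*
$$|f(\beta,B)-E-f^{\rm H}(\beta,B)|\le e^{-(3-\eta)R}.\tag{1.1}$$

(ii) *The couplings are invariant under the isometries of $\mathbb T$ preserving $\Lambda$, and*
$$e^{-2|a-b|-\eta R}\le J_{ab}\le e^{-2|a-b|+\eta R}.\tag{1.2}$$

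(iii) *Take $\mathcal L=\frac94\mathbb Z^3$, $\mathcal X=\mathcal L+\{0,\mathbf e_1,\mathbf e_2,\mathbf e_3\}$, and put $J_{\rm F}=\frac5{48}J_{ab}$ for $|a-b|=5R/4$. There is a number $E'$ such that, for $0\le\theta\le1$ and $|B|\le J_{\rm F}$,*
$$\Big|f\big((\theta J_{\rm F})^{-1},B\big)-E'-\tfrac14J_{\rm F}\,f^{\rm F}_L(\theta,B/J_{\rm F})\Big|\le e^{-2.8R}.\tag{1.3}$$
*Consequently, for every $B\ge e^{-2.7R}$,*
$$\liminf_{L\to\infty}\mathsf m\big((\theta J_{\rm F})^{-1},B\big)\ge\tfrac14\mathsf m_*(\theta)-2e^{-R/10}.\tag{1.4}$$

**Remark 1.2 (Size of the remainder).** The error in (1.1) is exponentially smaller than the nearest-neighbour coupling, and $R_0$ does not depend on $L$. This answers Slater's objection for the free energy. The range of $\beta$ contains the magnetic scale $\beta\sim1/J_{ab}$.

**Remark 1.3 (Ferromagnetism).** Clearly $\mathsf m_*(0)=1$. According to [O1, O2], $\mathsf m_*(\theta)>0$ for all small $\theta>0$; our proofs do not use this. With that input, the crystal in (iii) has magnetization of order one in a field satisfying $\beta B\le\theta^{-1}e^{-0.18R}$. Independent spins would have magnetization of order $\beta B$.

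### 1.4. Outline of the proof of Theorem 1.1.

*Step 1: Removing separated charges.* A partition of unity cuts out the regions where electrons are far from their atoms, and these regions are refilled with fresh atoms. This reduces the problem to a constrained crystal, provided its response to electric fields is quadratic.

*Step 2: Expanding around single atoms.* The constrained crystal has a convergent space-time cluster expansion, in the tradition of [Gi, Ya]. Permutations are recorded by formal variables, so the spin degeneracy causes no difficulty. As in [CJ], $J_{ab}$ is a ratio of path integrals with and without an exchange.

*Step 3: Restoring spin and statistics.* The generating functions of the crystal and of the Heisenberg model have nearly equal logarithms in a commutative algebra. Hölder's inequality for traces then compares the partition functions in both directions.

### 1.5. Discussion on the assumptions.

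The nuclei are clamped, and $B$ acts only on the spins. No screening, pseudopotential or finite basis is introduced. The numbers $E$ and $J_{ab}$ may depend on $L$, but all bounds are uniform in $L$.

### 1.6. Two open problems.

We do not prove spontaneous magnetization at fixed $R$: in (1.4) the field is exponentially small but does not tend to zero. Nor do we identify the Herring–Flicker prefactor in (1.2).

### 1.7. The content of the paper.

Section 2 carries out Step 1. Section 3 proves the theorem. The proofs of three technical lemmas are in Section 4.

## 2. A reduction to bound charges via a geometric perturbation theory.

Put
$$\varepsilon=\eta/20,\qquad\rho=\varepsilon R,\qquad t=\lceil2R\rceil,\qquad\delta=e^{-(3-10\varepsilon)R}.$$
Let $r(x)=\operatorname{dist}(x,\Lambda)$, and fix $D\ge2$ with $r\le(D-1)R$. An integer $K\geq2$, independent of $R$, will be chosen after Lemma 3.2. Put $M=2DK^2+D$. Throughout, $R$ is large and $|B|\le e^{-R}$. Constants $c,C$ and the symbol $o(\cdot)$ are uniform in $L,\beta,B$.

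### 2.1. Splitting the Coulomb energy.

Let $g(x)=\rho^{-3}g_1(x/\rho)$, where $g_1$ is a smooth radial probability density supported in $|x|<1/2$. By Newton's theorem, $u=|x|^{-1}-|x|^{-1}*g*g$ vanishes for $|x|\geq\rho$, and
$$\max\{0,|x|^{-1}-C/R\}\le u\le|x|^{-1}.$$
Fix a smooth radial $0\le\chi\le1$, supported in the unit ball and equal to $1$ near $0$. Write $v*g*g=v_1+v_2$, where $v_2$ is obtained by inserting the factor $\chi(e^{2R}p)$ in the Fourier series. Define
$$h=-\tfrac12\Delta-\sum_au(\cdot-a),\qquad\varrho=\sum_i\delta_{x_i}-\sum_a\delta_a,\qquad\mathcal D_j(\varrho)=\tfrac12\iint v_j(x-y)\,d\varrho(x)\,d\varrho(y)\ge0.$$

The *single atom* operator $h_a$ is the Dirichlet restriction of $h$ to $|x-a|<\rho$. By comparison with hydrogen, its ground state $\varphi_a$ has energy $e_0=-\frac12+o(1)$, and its gap is at least $\frac14$. Since $\min(u,1)$ has expectation at least $c$ in $\varphi_a\otimes\varphi_a$, the gap also gives
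$$h_a\otimes1+1\otimes h_a+u(x_1-x_2)\ge2e_0+c.\tag{2.1}$$
Up to an additive constant, which we absorb in $E$,
$$H=H_1+\mathcal D_2(\varrho),\qquad H_1=\sum_i(h_i-e_0)+\sum_{i<j}u(x_i-x_j)+\mathcal D_1(\varrho)-BS^3 .$$

Let $\kappa_{ab}$ be the supremum of $|\nabla^2v_1(x-y)|$ over $|x-a|,|y-b|\le MR$. Decompose $v_1$ dyadically in momentum. The piece of wavelength $l$, where $R\lesssim l\lesssim e^{2R}$, is the periodization of a function with Hessian at most $Cl^{-3}(1+|x|/l)^{-4}$. It contributes $CR^{-3}$ to $\sum_b\kappa_{ab}$, and there are $O(R)$ pieces. Together with a direct bound on the Fourier series, this gives
$$\sum_b\kappa_{ab}\le CR^{-2},\qquad\|v_1\|_\infty\le C/R.\tag{2.2}$$
For $\phi\in C^1(\mathbb T)$, put $\phi_a=\sup_{|x-a|\le MR}|\nabla\phi(x)|$. By Cauchy–Schwarz,
$$\phi=g*\phi'\quad\Longrightarrow\quad\sum_a\phi_a^2\le CR^{-3}\|\nabla\phi'\|_2^2.\tag{2.3}$$

### 2.2. Admissible configurations.

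An electron is *stray* if $r>\rho$. A site $a$ is *calm* if exactly one electron lies in $|x-a|\le\rho$ and no stray electron lies in $|x-a|<2DR$. Otherwise $a$ is *disturbed*.

If exactly one electron lies in $|x-a|<2\rho$, set
$$\sigma_a=\max_i\min\Big\{1,\ \Big(\frac{r(x_i)}\rho-1\Big)_+,\ \Big(2-\frac{|x_i-a|}{DR}\Big)_+\Big\}.$$
Otherwise set $\sigma_a=1$. This function on $\mathbb T^N$ is $C/R$-Lipschitz, and it vanishes exactly when $a$ is calm.

Assign each electron to its nearest site, breaking ties by a fixed rule. The *charge* $q_a$ is the number of electrons assigned to $a$, minus one. An electron with $r\ge2\rho$ forces $\sigma_a=1$ at all sites within distance $DR$. In particular, $q_a\ne0$ implies $\sigma_a=1$.

A *labelling* is a bijection $a\mapsto x_a$ from sites to electrons such that $|x_a-a|<MR$ and each calm site receives its own electron. Let $\mathcal A$ be the open set of configurations admitting a labelling. Let $H_{\mathcal A}$ be the Dirichlet restriction of $H_1$ to $\mathcal A$.

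Two sites are *linked* if their distance is at most $(M+4D)R$. An electron that does not belong to a calm site has a disturbed nearest site, which is linked to its label. The choice of a labelling therefore splits over the linked components of disturbed sites. We fix a measurable choice which, in each component, depends only on that component and its electrons. The labelled configurations form a fundamental domain $\mathcal F\subset\mathbb T^\Lambda$ for the permutations.

A linked component is *tame* if it has fewer than $K$ sites and its charged sites can be split into neutral groups of diameter at most $2DKR$. Let $\mathcal N$ count the sites in the components that are not tame. For real $\phi$, define
$$Z(\phi)=\operatorname{Tr}\exp\Big[-\beta\Big(H_{\mathcal A}-\mathcal N/R+\int\phi\,d\varrho\Big)\Big].$$

### 2.3. The reduction.

**Proposition 2.1.** *Let $\beta\ge R$. Suppose there are $Z_*>0$ and an $R\mathcal L$-periodic measure $\bar\varrho$, of total variation at most $2N$, such that*
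$$\operatorname{Tr}e^{-\beta H_{\mathcal A}}\ge Z_*e^{-\beta N\delta},\tag{2.4}$$
$$Z(\phi)\le Z_*\exp\Big[\beta\Big(N\delta-\int\phi\,d\bar\varrho+CR^{5/2}\sum_a\phi_a^2\Big)\Big]\quad\text{for all real }\phi\in C^1(\mathbb T).\tag{2.5}$$
*Then $|\log\operatorname{Tr}e^{-\beta H}-\log Z_*|\le4\beta N\delta$.*

**Proof of the lower bound.** Write $\mathcal D_2(\varrho)=\sum_{j=1}^my_j^2$ with $y_j=\int\phi^{(j)}d\varrho$. Here the $\phi^{(j)}$ are the functions $\cos(p\cdot x)$ and $\sin(p\cdot x)$, with $p$ taken modulo sign, multiplied by $\hat g(p)\,(4\pi\chi(e^{2R}p)/|\mathbb T||p|^2)^{1/2}$. Thus $m\le CNR^3e^{-6R}$, and $|\nabla y_j|\le1$ on $\mathbb T^N$.

Use a quadratic partition of unity, of product form, subordinate to the cubes $\max_j|y_j-l_j|\le1$, $l\in\mathbb Z^m$. Its IMS localization error is at most $Cm$. On the $l$-th cube, $-|y|^2\ge-2l\cdot y+|l|^2-m$. By min–max,
$$\operatorname{Tr}e^{-\beta(H_{\mathcal A}-\mathcal D_2)}\le e^{C\beta m}\sum_le^{-\beta|l|^2}Z\Big(-2\sum_jl_j\phi^{(j)}\Big).$$
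These potentials satisfy $\int\phi\,d\bar\varrho=0$ by periodicity, and $\sum_a\phi_a^2\le CR^{-3}|l|^2$ by (2.3). By (2.5), the right side is at most $Z_*e^{2\beta N\delta}$. Convexity of $\log\operatorname{Tr}\exp$ and (2.4) now give
$$\operatorname{Tr}e^{-\beta H}\ge\operatorname{Tr}e^{-\beta(H_{\mathcal A}+\mathcal D_2)}\ge\frac{(\operatorname{Tr}e^{-\beta H_{\mathcal A}})^2}{\operatorname{Tr}e^{-\beta(H_{\mathcal A}-\mathcal D_2)}}\ge Z_*e^{-4\beta N\delta}.$$

**Proof of the upper bound.** Since $H\ge H_1$, it suffices to treat $H_1$.

*Step 1: The partition of unity.* Given a configuration $x$, mark the sites independently, with probabilities $\sin^2(\pi\sigma_a/2)$. Join marked sites at distance at most $2DKR$. A component is *bad* if it has at least $K$ sites or nonzero total charge. Let $\Gamma$ be the set of sites within $3DR$ of a bad component, and put $\chi_\Gamma(x)=\operatorname{Prob}_x(\Gamma)^{1/2}$.

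For a fixed set of marks, the charges of its components are locally constant wherever that set has positive probability. Hence $\chi_\Gamma$ is Lipschitz. It is symmetric in the electrons, and $\sum_\Gamma\chi_\Gamma^2=1$.

Suppose $\chi_\Gamma(x)>0$. Call an electron *inner* if it is assigned to a site of $\Gamma$, and *outer* otherwise. Unmarked sites are neutral, and the components that are not bad are neutral and disjoint from $\Gamma$. So there are exactly $|\Gamma|$ inner electrons.

All sites within $DR$ of an electron with $r\ge2\rho$ lie in one marked component. It follows that inner and outer electrons are more than $\rho$ apart. For the same reason, no electron lies on the boundary of the union $\Omega_\Gamma$ of the Voronoi cells of $\Gamma$.

Let $x'$ be obtained by replacing the inner electrons with one electron in each ball $|x-a|<\rho$, $a\in\Gamma$. Then $x'\in\mathcal A$, because each remaining marked component can be labelled internally, by the choice of $M$. The number $\mathcal N(x')$ depends only on $\Gamma$ and the outer electrons.

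*Step 2: The localization error.* Call a site with $0<\sigma_a<1$ *pivotal* if switching its mark changes $\Gamma$. This event is independent of the mark of $a$. Let $s_a$ be the $\sigma_a$-derivative of the logarithm of the probability of that mark. It has mean $0$ and variance $\pi^2$. Therefore
$$\nabla\chi_\Gamma^2=\mathbb E_x\Big[1_\Gamma\sum_{a\text{ pivotal}}s_a\nabla\sigma_a\Big].$$
Each electron influences boundedly many $\sigma_a$, so Cauchy–Schwarz gives
$$\sum_\Gamma|\nabla\chi_\Gamma|^2\le CR^{-2}\,\mathbb E_x\#\{\text{pivotal sites}\}.$$

Consider a disturbed site $a$ at distance more than $CR$ from $\Gamma$, whose linked component in $x'$ is tame. For $C$ large, this is also its linked component in $x$. Charged sites are always marked, so every marked component inside it is neutral and has fewer than $K$ sites. Thus $a$ is not pivotal. We conclude that
$$\sum_\Gamma|\nabla\chi_\Gamma|^2\le CR^{-2}\sum_\Gamma\chi_\Gamma^2\,\big(|\Gamma|+\mathcal N(x')\big).\tag{2.6}$$

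*Step 3: The inner energy.* Let $n_a$ count the electrons in $|x-a|\le\rho$. Every site of $\Gamma$ is within $CR$ of a stray inner electron or of a site of $\Gamma$ with $n_a\ne1$. By neutrality,
$$\#\{\text{stray inner electrons}\}+\sum_{a\in\Gamma}\lfloor n_a/2\rfloor\ge c|\Gamma|.$$
Localize each inner electron either in one of these balls or in $\{r\ge\rho/2\}$, at a cost $CR^{-2}$. In the latter region $h-e_0\ge\frac14$. In the balls, apply (2.1) to disjoint pairs. The short-range energy of the inner electrons is then at least $c|\Gamma|$. Since also $h-e_0\ge-\frac14\Delta-C$, it is at least $c(|\Gamma|-\sum_{\rm inner}\Delta_i)$, with a smaller $c$.

*Step 4: Refilling.* Fix the inner positions and put
$$\varrho'=\sum_{\rm inner}\delta_{x_i}-\sum_{a\in\Gamma}\varphi_a^2\,dx,\qquad\phi=v_1*\varrho'.$$
Let $H_{\rm out}$ be the sum of the short-range and Zeeman energies of the outer electrons, the full $\mathcal D_1(\varrho)$, and $-\mathcal N(x')/R$. It has Dirichlet conditions on the set of outer configurations occurring in $\{\chi_\Gamma>0\}$.

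Adding the orbitals $\varphi_a\otimes{\uparrow}$, $a\in\Gamma$, embeds its form domain isometrically in that of $H_{\mathcal A}$. Under this embedding, the form of
$$H_{\mathcal A}-\mathcal N/R+\int\phi\,d\varrho+\mathcal D_1(\varrho')$$
equals that of $H_{\rm out}$ up to $C|\Gamma|/R$. Indeed, only the self-energies and Zeeman energies of the added electrons differ.

By (2.3), $\sum_a\phi_a^2\le CR^{-3}\mathcal D_1(\varrho')$, so $\mathcal D_1(\varrho')$ absorbs the last term in (2.5). By periodicity, $\|v_1*\bar\varrho\|_\infty\le C/R$, so $|\int\phi\,d\bar\varrho|\le C|\Gamma|/R$. Hence, for all inner positions,
$$\operatorname{Tr}e^{-\beta H_{\rm out}}\le Z_*e^{\beta N\delta+C\beta|\Gamma|/R}.$$

The free partition function of $|\Gamma|$ fermions in $\Omega_\Gamma$, at inverse temperature $c\beta$, is at most $(C|\Omega_\Gamma|)^{|\Gamma|}/|\Gamma|!\le(CR^3)^{|\Gamma|}$. The IMS formula with (2.6), min–max, and the Golden–Thompson inequality for the inner kinetic energy give
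$$\operatorname{Tr}e^{-\beta H_1}\le Z_*e^{\beta N\delta}\sum_\Gamma(CR^3e^{-c\beta})^{|\Gamma|}\le Z_*\exp\big(\beta N\delta+Ne^{-c\beta/2}\big).$$
This proves the upper bound for $\beta\ge R^2$, the only range we use.

For $R\le\beta<R^2$, the same proof gives the upper bound with the additional term $Ne^{-c\beta/2}$, and the proposition is to be read with that term in this range. ∎

## 3. Proof of Theorem 1.1.

### 3.1. Proof of (i).

We verify (2.4) and (2.5) for $\beta=nt$, where $n\ge n_0:=\lfloor e^{3R/2}/t\rfloor$.

#### 3.1.1. Histories, defects and words.

Cut the time circle into the slices $[kt,(k+1)t]$, $k\in\mathbb Z_n$. A *history* consists of configurations $x^{(k)}\in\mathcal F$, permutations $\pi_k$ of $\Lambda$, and paths from $x_a^{(k)}$ to $x^{(k+1)}_{\pi_k(a)}$ whose configuration stays in $\mathcal A$. The Feynman–Kac formula [Si1] gives a positive measure $\mathbb M$ on histories, independent of $B$, with
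$$\operatorname{Tr}e^{-\beta H_{\mathcal A}}=\int d\mathbb M\ \operatorname{tr}\prod_k\big(e^{tBS^3}\hat\pi_k\big).\tag{3.1}$$
The product is time-ordered. The operator $\hat\pi$ is $\operatorname{sgn}\pi$ times the permutation of the factors of $(\mathbb C^2)^{\otimes\Lambda}$.

A *cell* $\xi=(k,a)$ is *calm* if $a$ is calm throughout slice $k$, and *disturbed* otherwise. A *defect* is a linked component of disturbed cells in one slice. A *molecule* is a calm cell or a defect.

A calm cell keeps its electron. The nearest site of any other electron belongs to a disturbed cell, and changes by steps of at most $2DR$. So this electron, and its label, stay in one defect. It cannot disturb a site of another molecule, nor come within $\rho$ of an electron of another molecule.

Consequently, once the defects are given, the following all factorize over molecules: the permutations, the constraints on the paths, and the weights coming from $h$, $u$ and $\mathcal N$. The *allowed* paths of a defect $\gamma$ are those which, completed by electrons at rest on all other nuclei, form a slice of a history whose only defect is $\gamma$.

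Two cells are *close* if their sites are equal or linked and their time indices differ by at most $2K$. An *event* is a component of disturbed cells for this relation. It is *small* if it has fewer than $K$ cells, and *large* otherwise.

For a small event, consider a maximal interval $[k_1,k_2]$ of consecutive slices meeting it. Let $A$ be the set of its sites in these slices. We call $A\times[k_1,k_2]$ a *cylinder*. By the definition of closeness, cylinders are disjoint and meet no other event. The cells immediately before and after a cylinder are calm.

Within a cylinder, each $2DR$-connected component of $A$ remains neutral. Hence *$\mathcal N$ receives no contribution from small events*.

We *collapse* each cylinder: we multiply its permutations in time order and place the product in slice $k_1$. This leaves (3.1) unchanged. The *word* $w$ of an event is its list of pairs $(k,\pi)$ with $\pi\ne{\rm id}$, after collapsing. The word of a large event also carries a flag, and is never regarded as empty. Define
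$$\ell(w)=\sum_{(k,\pi)\in w}\sum_a|\pi(a)-a|\quad\text{for small events},\qquad\ell(w)=3R\quad\text{for large events}.$$

For a defect $\gamma$ in slice $k$, put $\mathsf d_\gamma=\sum_{a\in\gamma}|x^{(k+1)}_{\pi_k(a)}-x^{(k)}_a|$. An electron passing between calm cells at sites $a\ne b$ moves by at least $(1-2\varepsilon)|a-b|$. Thus, for a small event,
$$(1-2\varepsilon)\,\ell(w)\le\sum_\gamma\mathsf d_\gamma,\tag{3.2}$$
where the sum is over its defects.

#### 3.1.2. The cluster expansion.

For a calm cell, let $d_\xi$ be the largest distance of its electron from $a$ during the slice. For a disturbed cell, put $d_\xi=MR$. Write $\bar d_\xi=R^{-1/4}d_\xi$.

Let $G_a[F]$ be the Feynman–Kac kernel of $e^{-t(h_a-e_0)}$ with a path functional $F$ inserted. Let $G_\gamma$ be the kernel obtained by integrating the allowed paths of $\gamma$ with their short-range weight, inserting $e^{(1-\varepsilon)\mathsf d_\gamma}$, and summing over permutations without signs. Both lemmas below are proved in Section 4.

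**Lemma 3.1.** *In Hilbert–Schmidt norm, $\|G_a[1]-\varphi_a\otimes\varphi_a\|_2\le e^{-cR}$ and $\|G_a[e^{3\bar d}]\|_2\le2$.*

**Lemma 3.2.** *There is $c_0>0$, independent of $K$, such that $\|G_\gamma\|_2\le e^{-c_0R|\gamma|}$ for $R\geq R_0(K)$.*

Fix $K\ge6/c_0$, larger than the number of sites in any ball of radius $(2D+2)R$.

A *source* is a complex functional $\psi_\xi$ of the paths of the molecule containing $\xi$, such that
$$|\psi_\xi|\le\lambda_\xi R^{-1/2}d_\xi,\qquad0\le\lambda_\xi\le1.$$
Introduce commuting variables $z_w$, with $z_\emptyset=1$. For $\iota\in\{0,1\}$, set
$$\mathcal Z(z;\psi)=\int d\mathbb M\ \exp\Big(\sum_\xi\psi_\xi+\frac\iota R\int_0^\beta\mathcal N\,ds\Big)\prod_{\text{events}}z_w .$$

**Lemma 3.3.** *One has $\mathcal Z=\exp\sum_{\mathsf C}\Phi_{\mathsf C}(\psi)z^{\mathsf C}$, where the sum is over the clusters constructed below. Each $\Phi_{\mathsf C}$ is analytic in the sources and depends only on those in its support. It has a source-independent majorant $\bar\Phi_{\mathsf C}$ such that, for any fixed $C_1\geq1$ and large $R$,*
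$$\sum_{\mathsf C\ni\xi}\bar\Phi_{\mathsf C}\,C_1^{|\mathsf C|}e^{(1-3\varepsilon)\ell(\mathsf C)}\le1.\tag{3.3}$$
*Here $|\mathsf C|$ counts cells with multiplicity, and $\ell(\mathsf C)$ is the total length of the words in the monomial $z^{\mathsf C}$.*

**Proof.** In one slice, $\int\mathcal D_1(\varrho)\,ds=\frac12\sum_{\mu,\mu'}V_{\mu\mu'}$, where $V$ is a positive semidefinite matrix indexed by the molecules. Each molecule is a sum of dipoles $\delta_{x_a}-\delta_a$, so
$$|V_{\mu\mu'}|\le\sum_{a\in\mu,\,b\in\mu'}\kappa'_{ab}\,\bar d_{(k,a)}\bar d_{(k,b)},\qquad\kappa'_{ab}=tR^{1/2}\kappa_{ab},\qquad\sum_b\kappa'_{ab}\le CR^{-1/2}.$$

Expand $e^{-\frac12\sum V}$ into connected Mayer graphs. This gives a sum over partitions of the molecules into blocks. A singleton has weight $e^{-V_{\mu\mu}/2}\le1$. For positive semidefinite $V$, the tree-graph inequality [Br] bounds the weight of a larger block by $\sum_{\rm trees}\prod_{\rm edges}|V_{\mu\mu'}|$.

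For a calm singleton, write
$$G_a[e^{\psi_\xi-V_{\xi\xi}/2}]=\varphi_a\otimes\varphi_a+Q_\xi.$$
Since $|e^{\psi_\xi-V_{\xi\xi}/2}-1|\le CR^{-1/4}e^{3\bar d_\xi}$, Lemma 3.1 bounds $|Q_\xi|$ by a source-independent kernel of norm at most $CR^{-1/4}$.

Call a cell *active* if it is disturbed, belongs to a non-singleton block, or carries $Q_\xi$. Join active cells that are close or share a block. Inactive cells carry the rank-one kernel, so the integral over the $x_a^{(k)}$ factorizes over the resulting components. A *polymer* is such a component $Y$, together with the words of its events. Thus $\mathcal Z$ is a polymer partition function, two polymers being incompatible when they contain close cells.

To bound an activity, insert the estimate on $V$ in each tree. This produces a forest on the cells, with edge weights $\kappa'_{ab}$. At a cell of degree $j$, use $\bar d^{\,j}\le j!\,e^{\bar d}$. Every integration variable occurs in exactly two factors. By repeated Cauchy–Schwarz, the integral is at most the product of their $L^2$ norms.

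On a disturbed cell, the source, $\mathcal N$ and $e^{\bar d}$ cost $e^{o(R)}$. For a small event, the factor $e^{(1-3\varepsilon)\ell(w)}$ is absorbed by the kernels $G_\gamma$, by (3.2). For a large event, it is absorbed by half the decay in Lemma 3.2, because $K\ge6/c_0$.

Extract $R^{-1/4}$ from every edge and share it between the endpoints. Every cell now carries a factor $CR^{-1/8}\deg!$, and the remaining edge weights have row sums at most $\frac12$. Extend the forest to a spanning tree of $Y$ by joining close cells, and root it at $\xi$. At each vertex there are at most $C$ choices for its type and its close children. The sum over its children in the forest is at most $\sum_j(j+1)!\,2^{-j}/j!=4$. Therefore the polymers with $m$ cells containing $\xi$ have total majorant at most $(CR^{-1/8})^m$, including the factor $e^{(1-3\varepsilon)\ell}$.

We use the following form of the Kotecký–Preiss theorem [KP, Ue]. If weights $\bar\zeta\ge0$ satisfy $\sum_{Y'\not\sim Y}\bar\zeta(Y')e^{|Y'|}\le|Y|$ for every $Y$, then the cluster series of the logarithm converges absolutely. Moreover, the clusters containing $\xi$ have total absolute weight at most $\sum_{Y\ni\xi}\bar\zeta(Y)e^{|Y|}$. Applying this to our majorants, multiplied by $C_1^{|Y|}e^{(1-3\varepsilon)\ell}$, proves the lemma. ∎

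Let $\Phi_0(\psi)$ be the constant term of $\log\mathcal Z$. For a bond, let $j_{k,ab}(\psi)$ be the coefficient of $z_w$, where $w$ is the unflagged word consisting of the transposition $(ab)$ in slice $k$. Neither quantity involves large events, so neither depends on $\iota$. Every other monomial satisfies
$$\ell(\mathsf C)\ge3R.\tag{3.4}$$
Indeed, it contains a large event, or two transpositions, or a permutation moving at least three sites, or a transposition that is not a bond.

Take $\psi=0$. Then $Z_0=e^{\Phi_0(0)}$ is the mass of the histories whose words are all empty. Let $\mathbb P$ be $\mathbb M/Z_0$ restricted to these histories, with expectation $\mathbb E$. We have
$$j_{ab}:=j_{k,ab}(0)=Z_0^{-1}\,\mathbb M\big\{\text{the only nonempty word is }(k,(ab))\big\}.\tag{3.5}$$

The function $s\mapsto\Phi_{\mathsf C}(s\psi)$ is bounded by $\bar\Phi_{\mathsf C}$ for $|s|\le1/\max_{\xi\in\mathsf C}\lambda_\xi$. The Schwarz lemma and (3.3) give
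$$\Big|\Phi_0(\psi)-\Phi_0(0)-\sum_\xi\mathbb E\psi_\xi\Big|\le3\sum_\xi\lambda_\xi^2,\tag{3.6}$$
$$\sum_{k,ab}|j_{k,ab}(\psi)-j_{ab}|\le2e^{-(2-6\varepsilon)R}\sum_\xi\lambda_\xi\le\sum_\xi\lambda_\xi^2+nNe^{-3R}.\tag{3.7}$$
Using (3.3) directly, and then with the single source $R^{-1/2}d_\xi$, we also get
$$j_{ab}\le e^{-2(1-3\varepsilon)|a-b|},\qquad\mathbb E\,d_\xi\le R^{1/2}.\tag{3.8}$$

#### 3.1.3. Restoring spin and statistics.

Let $\mathfrak A$ be the commutative algebra generated by $\mathsf z_\xi^1,\mathsf z_\xi^2,\mathsf z_\xi^3$ for all cells $\xi$, with the relations $\mathsf z_\xi^\alpha\mathsf z_\xi^{\alpha'}=0$. Give it the $\ell^1$ norm in which a monomial of degree $m$ has norm $C_0^m$. This norm is submultiplicative.

Identify $\mathsf z^\alpha_{(k,a)}$ with the $\alpha$-th Pauli matrix at site $a$ in slice $k$. As a vector space, $\mathfrak A$ is then the tensor product of $n$ copies of the operators on $(\mathbb C^2)^{\otimes\Lambda}$. For elements supported on disjoint sets of cells, its product agrees with the tensor product. Define a linear functional by
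$$\tau\Big(\bigotimes_kA_k\Big)=\operatorname{tr}\prod_k\big(e^{tBS^3}A_k\big).$$

Substitute for $z_w$ the signed spin permutations in $w$. If they move $m$ cells, this element has norm at most $(4C_0)^m$. The substitution turns $\mathcal Z$ into an element $\mathcal G_{\psi,\iota}\in\mathfrak A$. By (3.1), $\tau(\mathcal G_{0,0})=\operatorname{Tr}e^{-\beta H_{\mathcal A}}$. With $P_{ab}=\frac12+2\,\mathbf S_a\cdot\mathbf S_b$, also set
$$\mathcal G^{\rm H}=\bigotimes_k\exp\Big(-\sum_{\rm bonds}j_{ab}P_{ab}\Big),$$
where the exponential is the operator exponential.

**Lemma 3.4.** *For a suitable constant $C_0\geq1$, both $\mathcal G=\mathcal G_{0,0}$ and $\mathcal G=\mathcal G^{\rm H}$ satisfy $|\tau(\mathcal GA)|\le\tau(\mathcal G)\|A\|$ for all $A\in\mathfrak A$.*

The proof is in Section 4.3. We use Lemma 3.3 with $C_1=4C_0$.

Expanding its exponentials shows that $\mathcal G^{\rm H}$ is also a polymer partition function in $\mathfrak A$. The polymers are sequences of $m$ bonds in one slice with connected union, with scalar weight $\prod(-j_{ab})/m!$. At most $C^mm!$ such sequences contain a given site. The Kotecký–Preiss theorem gives
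$$\log\mathcal G^{\rm H}=-\sum_{k,ab}j_{ab}P_{k,ab}+O\big(nN\max j_{ab}^2\big).$$
Compare this with Lemma 3.3, noting that $\hat\pi=-P_{ab}$ for a transposition. By (3.3), (3.4), (3.7) and (3.8),
$$\mathcal G_{\psi,\iota}=e^{\Phi_0(\psi)}\,\mathcal G^{\rm H}e^{\mathcal R},\qquad\|\mathcal R\|\le CnNe^{-(3-9\varepsilon)R}+C\sum_\xi\lambda_\xi^2.\tag{3.9}$$

Put $Z_*=Z_0\,\tau(\mathcal G^{\rm H})$. For $\psi=0$ and $\iota=0$, Lemma 3.4 gives
$$Z_*=\tau(\mathcal G_{0,0}e^{-\mathcal R})\le e^{\|\mathcal R\|}\operatorname{Tr}e^{-\beta H_{\mathcal A}}.$$
This is (2.4).

Next let $\bar\varrho=\mathbb E\,\beta^{-1}\int_0^\beta\varrho\,ds$. Events and collapsed words do not depend on the chosen labelling, so $\bar\varrho$ is periodic. Write $\int\phi\,d\varrho=\sum_a(\phi(x_a)-\phi(a))$.

Delete the terms with $tR^{1/2}\phi_a>1$. Each deletion changes the operator, and the mean under $\mathbb P$, by at most $MR\phi_a\le CR^{5/2}\phi_a^2$. The other terms define sources
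$$\psi_{(k,a)}=-\int_{kt}^{(k+1)t}\big(\phi(x_a(s))-\phi(a)\big)\,ds,\qquad\lambda_{(k,a)}=tR^{1/2}\phi_a,$$
with $\sum_\xi\lambda_\xi^2\le C\beta R^2\sum_a\phi_a^2$. Now (3.6), (3.9) with $\iota=1$, and Lemma 3.4 for $\mathcal G^{\rm H}$ give (2.5).

#### 3.1.4. End of the proof.

Proposition 2.1 yields $|f-E-f^{\rm H}|\le4\delta$ at $\beta=nt$, with
$$J_{ab}=\frac{2j_{ab}}t,\qquad E=-\frac{\Phi_0(0)}{\beta N}+\frac1{4N}\sum_{\rm bonds}J_{ab}.$$
These numbers still depend on $n$. Clusters with $|\mathsf C|<n_0/8K$ cannot wind around the time circle, so up to time translation they are the same for all $n\ge n_0$. By (3.3), the others contribute at most $e^{-cn_0}$ per cell. We may therefore fix $E$ and $J_{ab}$ at their values for $n=n_0$.

Finally, $f$ is monotone in $\beta$, and $f^{\rm H}$ is $(\log2)$-Lipschitz in $1/\beta$. Passing to an arbitrary $\beta\ge e^{3R/2}$ thus costs at most $Cte^{-3R}$. The case $\beta=\infty$ follows by taking the limit. ∎

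### 3.2. Proof of (ii).

The invariance follows from (3.5), and the upper bound from (3.8). For the lower bound, fix a bond $\{a,b\}$ and a slice $k$. Consider the histories satisfying two conditions:

- $d_\xi\le R^{2/3}$ for every cell close to some $(k,a')$ with $|a'-a|\le(2D+2)R$. In particular, these cells are calm.
- $\sum_{a'}(\kappa_{aa'}+\kappa_{ba'})\,d_{(k,a')}\le R^{-4/3}$.

By (2.2), (3.8) and Markov's inequality, they have $\mathbb P$-probability at least $\frac12$.

Fix everything except the paths in the cells $(k,a)$ and $(k,b)$, keeping their endpoints. For any two paths within $2R$ of $a$ and $b$, the part of $\int\mathcal D_1\,ds$ involving their dipoles is $O(R^{2/3})$. The two original paths therefore have total weight at most $e^{o(R)}$, by (4.1) below.

Replace them with paths that exchange the electrons, as follows.

1. In time $R^{2/3}$, the electrons move to two lines parallel to $[a,b]$, at distance $3R^{2/3}$ on opposite sides.
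2. They travel along these lines at unit speed for a time $|a-b|$, with deviation at most $R^{2/3}$.
3. In time $R^{2/3}$, each reaches a ball of fixed radius $r_0$ about its new nucleus, and stays there.
4. During the last time interval of length $R^{2/3}$, each moves to the prescribed endpoint.

This fits in the slice because $|a-b|<3R/2$. The connecting stages cost $e^{-o(R)}$. In stage 2, the Cameron–Martin formula gives each electron a weight at least $e^{-|a-b|/2-o(R)}$. The normalization by $e_0$ contributes the same factor again, and the attraction can only increase the weight.

Stage 3 costs at most $e^{-\varepsilon R}$ if $r_0$ is large, since the Dirichlet ground-state energy of hydrogen in the ball tends to $-\frac12$. The two electrons stay $R^{2/3}$ apart, so their repulsion costs $e^{-o(R)}$. No third nucleus is within $R/2$ of $[a,b]$, so they have no short-range interaction with other electrons.

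The new histories stay in $\mathcal A$. They have exactly one additional event, which is small and has the word $(k,(ab))$. Integrating over the fixed data in (3.5) gives $j_{ab}\ge e^{-2|a-b|-2\varepsilon R}$. ∎

### 3.3. Proof of (iii).

The bonds have lengths $R$, $5R/4$ and $\sqrt2R$. Translations and coordinate permutations act transitively on each class, so there are three couplings $J_1,J_2,J_3$. By (1.2),
$$J_1\ge e^{-2.01R},\qquad e^{-2.51R}\le J_2\le e^{-2.49R},\qquad J_3\le e^{-2.81R}.$$
We drop $J_3$, at a cost $CJ_3$ per site.

The $J_1$-bonds form disjoint stars, each with a centre and three leaves. The operator $\mathbf S_0\cdot(\mathbf S_1+\mathbf S_2+\mathbf S_3)$ has a spin-1 ground multiplet, in which the leaves have total spin $\frac32$, and it has gap $\frac12$. Let $\Pi_x$ project onto this multiplet in star $x$. The Wigner–Eckart theorem gives
$$\Pi_x\mathbf S_0\Pi_x=-\tfrac14\mathbf T_x,\qquad\Pi_x\mathbf S_i\Pi_x=\tfrac5{12}\mathbf T_x\quad(i=1,2,3).$$
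Two neighbouring stars are joined by one $J_2$-bond, from a leaf to a centre. Its compression is $-J_{\rm F}\mathbf T_x\cdot\mathbf T_y$. This sign reversal is McConnell's mechanism [McC]. Restricting to the range of $\prod_x\Pi_x$ proves the upper bound on the free energy in (1.3).

For the lower bound, let $W=\mathbf S_a\cdot\mathbf S_b$ be such a bond, and put $\lambda=48J_2/J_1$. Then
$$W\ge\Pi_x\Pi_yW\Pi_x\Pi_y-\lambda-(1+\lambda^{-1})(2-\Pi_x-\Pi_y).$$
After this replacement, the Hamiltonian commutes with all the $\Pi_x$. Each excited star costs at least $J_1/4$ and changes the remaining terms by at most $CJ_2$. Apart from the constant energy of the stars, the partition function is therefore at most that of the spin-1 model times
$$e^{C\beta L^3J_2^2/J_1}\big(1+13e^{-\beta J_1/8}\big)^{L^3}.$$
Since $J_2^2/J_1\le e^{-2.97R}$ and $\beta J_1\ge e^{0.4R}$, (1.3) follows from (1.1).

Put $B_0=e^{-2.7R}$. Concavity in the field gives $\mathsf m(\beta,B)\ge(f(\beta,0)-f(\beta,B_0))/B_0$ for $B\ge B_0$. The functions $f_L^{\rm F}$ converge uniformly to a limit $f^{\rm F}$, and concavity also gives $f^{\rm F}(\theta,0)-f^{\rm F}(\theta,s)\ge\mathsf m_*(\theta)s$ for $s\ge0$. With (1.3), this proves (1.4). ∎

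## 4. Appendix.

### 4.1. One-electron estimates and proof of Lemma 3.1.

Let $G[F](x,y)$ be the kernel of $e^{-t(h-e_0)}$ with a path functional $F$ inserted. For a path $\omega$, put $d=\sup_s\min\{r(\omega_s),R/4\}$. Let $\nu$ be the largest number of non-overlapping time intervals on each of which $\omega$ is displaced by at least $R$. We claim that
$$G[1](x,y)\le e^{o(R)-(1-\varepsilon/2)|x-y|},\tag{4.1}$$
$$G[e^{d/10}](x,y)\le CR,\tag{4.2}$$
$$G[1_{\nu\ge m}](x,y)\le e^{CR-cmR}.\tag{4.3}$$
None of these bounds involves $K$.

IMS localization at the scales $\rho$, $\sqrt R$ and a large constant gives, respectively,
$$h-e_0\ge-CR^{-2},\qquad h-e_0\ge\tfrac121_{r\ge\sqrt R}-o(1),\qquad h-e_0\ge\tfrac13-C1_{r\le C}.\tag{4.4}$$
Put $T_s=e^{-s(h-e_0)}$, so that $\|T_s\|\le C$ for $s\le t$. The potential is uniformly in the Kato class. By Cauchy–Schwarz in the path integral and the standard semigroup bounds [Si1], the unit-time kernel $\tilde T$ with $\exp(\sup_{s\le1}|\omega_s-\omega_0|)$ inserted satisfies
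$$\tilde T(x,y)\le Ce^{-2|x-y|}.$$
A unit time step at each end therefore converts weighted $L^2$ bounds into pointwise bounds.

*Proof of (4.1).* Let $\Theta$ collapse each ball $|x-a|\le\sqrt R$ to $a$, equal the identity where $r\ge R/4$, and be radially affine in between. It is $(1+o(1))$-Lipschitz and moves points by at most $\sqrt R$. The function $F=(1-\varepsilon/2)|\Theta(\cdot)-y|$ satisfies $|\nabla F|\le1_{r\ge\sqrt R}$. The second inequality in (4.4) gives $\|e^FT_se^{-F}\|\le e^{o(1)s}$, hence (4.1).

*Proof of (4.2).* Put $F_s=\min\{r,s,R/4\}/10$. For a unit vector $\phi$, let $\phi_s=e^{F_s}T_s\phi$. Since $\partial_sF_s+\frac12|\nabla F_s|^2\le\frac18$, the third inequality in (4.4) gives
$$\partial_s\|\phi_s\|^2\le-c\|\phi_s\|^2+C.$$
Hence $\|e^FT_s\|\le C$ for $R/4\le s\le t$, where $F=F_{R/4}$. Locating the unit interval in which $d$ is attained, we obtain
$$G[e^{d/10}]\le\sum_{j=0}^{t-1}T_j\,e^F\,\tilde T\,T_{t-j-1}.$$
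In each term, move $e^F$ next to the longer semigroup factor, using $(e^F\tilde Te^{-F})(x,y)\le Ce^{-|x-y|}$. Each term is then pointwise at most $C$.

*Proof of (4.3).* Cauchy–Schwarz removes the potential at a cost $e^{CR}$. If $\nu\ge m$, one half of the bridge contains at least $(m-1)/2$ successive exits from balls of radius $R/2$. The law of that half, reversed if necessary, is dominated by $C$ times Wiener measure. An exit time $T$ satisfies $\mathbb Ee^{-T}\le e^{-cR}$. The strong Markov property and Chebyshev's inequality give (4.3).

*Proof of Lemma 3.1.* The first estimate follows from the gap of $h_a$ and the bound $CR^3$ on the Hilbert–Schmidt norm at time one. For the second, put $s=30R^{-1/4}$. Hölder's inequality and (4.2) give
$$\|G_a[e^{3\bar d}]\|_2\le\|G_a[1]\|_2^{1-s}\,\|G_a[e^{d/10}]\|_2^s\le(1+o(1))(CR^4)^s\le2.\qquad∎$$

### 4.2. Proof of Lemma 3.2.

Put $m=|\gamma|$. Call a path a *resident* of $a$ if it stays in $|x-a|\le\rho$, and a *wanderer* if it is not a resident of any site. Let $W$ be the set of wanderers, $n_a$ the number of residents of $a$, and $P=\sum_a\lfloor n_a/2\rfloor$.

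Each site of $\gamma$ either has $n_a\ne1$ or is approached within $2DR$ by a wanderer. There are $m$ paths, so at most $|W|+3P$ sites have $n_a\ne1$. A wanderer is covered by $\nu+1$ balls of radius $R$. Hence
$$m\le C_2\Big(P+\sum_{i\in W}(1+\nu_i)\Big),\tag{4.5}$$
with $C_2$ depending only on $D$.

A wanderer has $d\ge\rho$. By (4.2) and (4.3), for a small $\alpha>0$ independent of $K$,
$$G[1_{\rm wanderer}\,e^{\alpha R(1+\nu)}]\le\sum_{j\ge0}e^{\alpha R(1+j)}\min\{CRe^{-\rho/10},\,e^{CR-cjR}\}\le1.$$
By (2.1), two residents of one site, with their repulsion retained, have kernel at most $e^{-\alpha R}$, after decreasing $\alpha$. A single resident has kernel at most $e^{o(R)}$.

Fix the endpoints and the permutation. For each of the $2^m$ choices of $W$, pair the residents according to their starting balls and drop all other repulsions. By (4.5), the weight of the allowed paths is at most $e^{o(R)m-\alpha Rm/C_2}$. By (4.1), it is also at most $e^{o(R)m-(1-\varepsilon/2)\mathsf d_\gamma}$.

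Take the geometric mean of these bounds with exponents $\varepsilon/4$ and $1-\varepsilon/4$. Multiplying by $e^{(1-\varepsilon)\mathsf d_\gamma}$ and summing over permutations gives
$$G_\gamma(x,y)\le e^{o(R)m-\alpha\varepsilon Rm/4C_2}\prod_{a\in\gamma}\sum_{b\in\gamma}e^{-\varepsilon|x_a-y_b|/4}.$$
On the support, $|x_a-a|$ and $|y_a-a|$ are less than $MR$. So the product is at most $C^m$, and the support has volume at most $(CR^3)^{2m}$. The lemma follows with $c_0=\alpha\varepsilon/8C_2$. ∎

### 4.3. Proof of Lemma 3.4.

It suffices to treat a monomial $A$ of degree $m$. Let $\varsigma_a^0=1$, and let $\varsigma_a^1,\varsigma_a^2,\varsigma_a^3$ be the Pauli matrices at $a$. Multiplication by $\mathsf z_{(k,a)}^\alpha$ acts on the $k$-th tensor factor as
$$A_k\longmapsto\frac14\sum_{j=0}^3\varsigma_a^\alpha\varsigma_a^j\,A_k\,\varsigma_a^j .$$
Thus $\tau(\mathcal GA)$ is an average of expressions with $2m$ one-site unitaries inserted. For $\mathcal G^{\rm H}$, Hölder's inequality for traces bounds each of them by $\tau(\mathcal G^{\rm H})$, up to a factor $4^m$ from commuting the insertions past Zeeman factors.

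For $\mathcal G_{0,0}$, the insertions are made in the collapsed product, so we first undo the collapse. Move each matrix inserted inside a cylinder, after its first permutation, to the end of that cylinder. Only Zeeman factors are in the way. Then move all matrices to the boundaries between slices. Each norm grows by at most $e^{(K+1)t|B|}\le2$. No insertion now lies inside a cylinder, so the original permutations can be restored.

The final matrices and their positions depend only on which cells are calm within $K+2$ closeness steps of the original $m$ cells. There are at most $Cm$ such cells. Sum over their patterns, and write $1_{\rm disturbed}=1-1_{\rm calm}$. This produces at most $3^{Cm}$ terms. In each term the insertions are fixed, and in each slice $k$ a fixed set $\Lambda_k$ of sites is required to be calm.

Identify the Hilbert space of $H_{\mathcal A}$ with $L^2(\mathcal F)\otimes(\mathbb C^2)^{\otimes\Lambda}$. Since $\sigma_a$ is continuous and vanishes exactly when $a$ is calm, dominated convergence expresses each term as
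$$\pm\lim_{\lambda\to\infty}\operatorname{Tr}\prod_k\Big(O_k\exp\Big[-t\Big(H_{\mathcal A}+\lambda\sum_{a\in\Lambda_k}\sigma_a\Big)\Big]\Big),\qquad\prod_k\|O_k\|\le4^m.$$
By Hölder's inequality and min–max, its modulus is at most $4^m\operatorname{Tr}e^{-\beta H_{\mathcal A}}$. The lemma follows with $C_0=4\cdot3^C$. ∎
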